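\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\mass}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\ini}{\mathrm{in}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\title{Almost total anomalous dissipation from rest\\ under spatially smooth forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct uniformly bounded smooth solutions of the three-dimensional Navier--Stokes equations, with viscosities tending to zero, that start from rest and dissipate all but an arbitrarily small fraction of their energy in unit time. The forces converge in $L^p_tC^k_x$ for every $p<\infty$ and every $k$. The small scales are thus produced by the nonlinearity, within a class of data and forces for which the Euler equations are locally well posed.
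\end{abstract}

\section{Introduction}

We study the vanishing viscosity limit for a fluid that is initially at rest,
\begin{equation}\label{eq:NS}
\begin{cases}
\partial_tU+U\cdot\nabla U+\nabla p=\nu\Delta U+F,\quad \nabla\cdot U=0&\text{in }[0,1]\times\T^3,\\
U(0,\cdot)=0&\text{on }\T^3.
\end{cases}
\end{equation}
Here $\T=\R/2\pi\mathbb Z$, and all tori carry their normalized measure. Our main result is that forces which are smooth in space, uniformly in the viscosity, can cause \emph{almost total anomalous dissipation}.

\begin{theorem}\label{thm:main}
For every $\eta\in(0,1)$ there are viscosities $\nu_j\to0$, forces $F_j\in C^\infty([0,1]\times\T^3)$ and a force $F$ with
\begin{equation}\label{eq:force}
F_j\to F\quad\text{in }L^p([0,1],C^k(\T^3))\quad\text{for all }p<\infty\text{ and }k\in\mathbb N,
\end{equation}
such that the solutions $U_j$ of \eqref{eq:NS} are smooth on $[0,1]\times\T^3$, satisfy $|U_j|\le2$, and obey
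\begin{equation}\label{eq:main}
2\nu_j\int_0^1\|\nabla U_j(t)\|_{L^2}^2\,dt\ge1-\eta,\qquad \|U_j(1)\|_{L^2}^2\le\eta .
\end{equation}
\end{theorem}

By weak--strong uniqueness, $U_j$ is the only Leray solution with its viscosity, datum and force.

\subsection{Background}

Smooth solutions of \eqref{eq:NS} satisfy
\begin{equation}\label{eq:energy}
\frac d{dt}\|U\|_{L^2}^2=-2\nu\|\nabla U\|_{L^2}^2+2\int F\cdot U .
\end{equation}
The zeroth law of turbulence asserts that the viscous term in \eqref{eq:energy} survives the limit $\nu\to0$ even though the fluid is driven only at large scales \cite{Frisch}. The hypothesis on the driving is essential. Oscillating data or forces make even the heat equation dissipate, whereas the law attributes the small scales to the nonlinearity.

Bru\`e and De Lellis \cite{BDL} explain why the problem has a threshold at one derivative. If the data and forces are bounded in a space that embeds in $C^{1,\alpha}$, there is no anomalous dissipation as long as the limiting Euler solution stays Lipschitz. An example above the threshold must therefore contain a finite time Euler singularity. That singularity must also carry a positive amount of energy to arbitrarily small scales, and the flow must be controlled until viscosity has removed this energy. Theorem~\ref{thm:main} gives such an example.

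\subsection{Previous work}

\subsubsection{Anomalous dissipation examples}

For a passive scalar in a prescribed rough flow there are now many examples \cite{DEIJ,CCS,EL,AV,BSW,FM}. Our starting point is the flow of Hess-Childs and Rowan \cite{HCR}, which dissipates all the energy of every mean-zero scalar. They identify the corresponding statement for the fluid equations as the real goal, and their strategy of moving almost everything from one scale to the next, with summable losses, is also ours.

For \eqref{eq:NS} with fixed smooth data, the first example is \cite{BDL}, with forces bounded in $C^0_tC^\alpha_x$ for all $\alpha<1$. Later works obtain Onsager-critical regularity \cite{BCCDS,CP}, total dissipation \cite{Ch}, dissipation spread out in time \cite{Ch,JS}, and other geometries \cite{Li}. In all of these a mixing flow is prescribed and maintained by the force, while one velocity component is a passive scalar. The force then contains every scale of the mixing flow, and it is not bounded in $L^1_tC^{1}_x$.

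\subsubsection{Connections with other problems}

C\'ordoba and Mart\'inez-Zoroa \cite{CMZ1,CMZ2} built forced singularities from a sequence of layers, each amplified by the preceding ones, with the errors of a high order approximation placed in the force. We use both ideas. Their method led in 2026 to blow-up from smooth data for the Euler equations and for the smoothly forced Navier--Stokes equations, in work of Alp\"oge--Buckmaster, OpenAI and others; see \cite{ABC,Zheng,LR} and the references there. These theorems assert the blow-up of a norm and give no lower bound on the dissipation as $\nu\to0$. We do not use them.

Several other ingredients are classical. The cores of our convection rolls realize Brenier's one-dimensional generalized flow with quadratic pressure \cite{Brenier}. We stop the rolls by the Kelvin--Orr mechanism \cite{Orr}. Large amplitude expansions with unknown phases were developed by Cheverry \cite{Cheverry}, and high order approximate solutions of unstable flows by Grenier \cite{Grenier}. We compute modulo negligible families, as in Colombeau's algebras \cite{Colombeau}.

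\subsection{Contributions}

To our knowledge, Theorem~\ref{thm:main} is the first example of anomalous dissipation on $\T^3$ with a fixed smooth datum and forces bounded in $L^1_tC^k_x$ for every $k$. Beyond negligible errors and seeds, the force only bends the fluid on scales that are subpolynomial in the active one. The mixing is done by the fluid itself.

The proof has three main new ingredients. The first is a step that moves almost all the energy of a layered flow to much finer layers while barely increasing the relevant vorticity. The second is a class of layer profiles that reproduces itself with summable losses. The third is a treatment of the three-dimensional flow created by the dissipation itself.

The result has limitations. The forces depend on $j$, and the viscosities form a particular sequence. We do not reach $p=\infty$ in \eqref{eq:force}, for a reason explained in Subsection~\ref{ss:heur}. The dissipation concentrates at the final time. Finally, the solutions are very unstable, so the theorem says nothing about generic forces.

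\subsection{Outline of contents}

Section~\ref{sec:outline} describes the mechanism and states the inductive result, Proposition~\ref{prop:cycle}. Section~\ref{sec:step} constructs one step of the cascade. Section~\ref{sec:total} proves Proposition~\ref{prop:cycle} and Theorem~\ref{thm:main}. The analytic lemmas are proved in Appendix~\ref{app:lin}, and the rolls are constructed in Appendix~\ref{app:rolls}.

\section{Definition of the flows and proof outline}\label{sec:outline}

Points are $(x_h,z)$ with $x_h=(x,y)$, and velocities are $u=(v,\theta)\in\R^2\times\R$. From now on $\nabla$, $\dv$, $\curl$ and $\Delta_h$ are horizontal, with $\nabla^\perp=(-\partial_y,\partial_x)$, while $\nabla_3$, $\dv_3$ and $\Delta$ are three-dimensional. We fix $\eta\le1/2$ and prove \eqref{eq:main} with $C\eta$ in place of $\eta$.

\subsection{Heuristic argument}\label{ss:heur}

The energy is carried by vertical jets $\theta\approx\pm1$, arranged in thin layers normal to $e_2$. Tilting the jets at a rate $g(t)/2$ makes the horizontal velocity feel the buoyancy force $\theta g$. A force that is smooth in space can produce such a tilt, and it then acts at the scale of the layers because $\theta$ does. Each step of the cascade has two stages.

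In the \emph{roll stage}, pulses of gravity normal to the layers amplify a tiny seed into thin convection rolls that cross the layers. The rolls make slightly less than a quarter turn. Almost all the variance of $\theta$ then oscillates at the wavelength of the rolls, and a weak monotone stratification remains.

In the \emph{shear stage}, one pulse of gravity along the layers turns this stratification into a shear. The shear tilts the rolls, which stops them, and stretches $\theta$ into new layers nearly parallel to the old ones. The frequency increases by a factor $T$, while the vertical vorticity increases only by a factor $A^2\ll T$. A \emph{cycle} consists of $100$ steps. Its last step has no shear stage and leaves very flat layers normal to $e_1$, from which the next cycle starts.

A periodic tilt cannot be uniform in $z$, so the cycles take place in a decreasing sequence of slabs. This matters when viscosity finally acts. It lowers the momentum flux $\theta^2$ by order one inside the last slab and not outside. Over a time $t$, the resulting acceleration tilts the jets at a rate of order $t$. Layers of thickness $\delta$ tolerate this if $t^3\ll\delta$. On the other hand, the force that drives the cycle has size about $\delta/t^3$. We therefore take $t=\delta^{1/3+o(1)}$, and the force belongs to every $L^p_t$ with $p<\infty$.

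No stability theory is needed. We solve the equations to all orders in a large parameter and put the error in the force.

\subsection{The moving frame}

Let $\gamma(t,z)\in\R^2$, and relate the physical velocity $U$ to $u=(v,\theta)$ by
\[
U(t,x_h+\gamma,z)=\big(v+\gamma_t+\theta\gamma_z,\ \theta\big)(t,x_h,z).
\]
Put $g=-2\gamma_{tz}$, $\partial_z^\gamma=\partial_z-\gamma_z\cdot\nabla$, $\Delta_\gamma=\Delta_h+(\partial_z^\gamma)^2$ and $D=\partial_t+u\cdot\nabla_3$. By the chain rule, the Navier--Stokes equations with force
\begin{equation}\label{eq:F}
F=(\gamma_{tt}-\nu\gamma_{tzz},0)+f\,(\gamma_z,1),\qquad f\text{ scalar},
\end{equation}
are equivalent to
\begin{gather}
Du+\nabla_3p=\nu\Delta u+(\theta g,f)+E,\qquad \dv_3u=0,\label{eq:frame}\\
E=(E_h,E_3):=\nu(\Delta_\gamma-\Delta)u+\big(\gamma_z\partial_z^\gamma p-\gamma_{zz}\theta^2+\nu[\Delta_\gamma,\gamma_z]\theta,\ \gamma_z\cdot\nabla p\big).\notag
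\end{gather}

\subsection{Constructing one cycle}

Let $J=100$. The letter $C$ denotes absolute constants. After these we fix a large integer $L$, and then a large $K_0$. A cycle has integer parameters $K\ge K_0$, $P\ge P_0(K)$ and $\Lambda_1$, where
\begin{equation}\label{eq:range}
A:=P^K,\qquad A^K\le\Lambda_1\le A^{10^5K}.
\end{equation}
For $1\le n\le J$ we define the aspect ratios $T_n$, the rates $S_n$ and the frequencies $\Lambda_n,\lambda_n$ by
\begin{gather*}
T_n=A^{2J-n},\qquad S_n=A^{L+2n}\Lambda_1^{1/3},\qquad \Lambda_0=A^{-12J}\Lambda_1,\\
\Lambda_{n+1}=T_n\Lambda_n,\quad\lambda_n=A\Lambda_n\quad(n<J),\qquad \Lambda_{J+1}=\lambda_J=A^{14J}\Lambda_J=A^{16250}\Lambda_1 .
\end{gather*}
We choose $L$ and $K_0$ so that, for the finitely many exponents $C$ that occur,
\begin{equation}\label{eq:hier}
A^C\Lambda_1\le S_1^3,\qquad A^{CL}\le\Lambda_1^{1/100},\qquad P^C\le A^{1/10}.
\end{equation}
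We also set $\eps=(\log\log P)^{-16}$, $Q=\exp\sqrt{\log P}$ and $w_*=\eps^{C_*}$, with $C_*$ from Lemma~\ref{lem:rolls}. Primes denote the parameters of the next cycle:
\[
P'=\lceil P^{1+1/K}\rceil,\qquad K'\in\{K,K+1\},\qquad\Lambda_1'=\Lambda_{J+1}.
\]
Then $A\le A'\le A^{1+3/K}$ and $A^{50J}\le S_1'/S_1\le A^{55J}$.

A viscosity is \emph{ordinary} if $0<\nu\le A^{-3J}S_1\Lambda_{J+1}^{-2}$, and \emph{terminal} if $\nu=PS_J/(T_J\Lambda_J^2)$. The terminal viscosity of the next cycle is ordinary for the present one, and the ordinary threshold decreases from each cycle to the next.

For fixed $K$, we regard every object as a family indexed by all the remaining data, including $P$ and $\nu$. Estimates are uniform in this index, and $o(1)$ refers to $P\to\infty$. A family is \emph{negligible} if each of its derivatives decays faster than every power of $P$. Note that $Q$ and $\exp(\eps^{-k})$, for fixed $k$, are $P^{o(1)}$.

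\begin{definition}\label{def:square}
A function $\Theta\in C^1(\T)$ is an \emph{$(\eps,q,w)$-square wave} if, for each sign, there is $c_\pm$ with $|c_\pm\mp\pi/2|\le\eps^{1/2}$ such that $\Theta$ vanishes somewhere in $[c_\pm-w,c_\pm+w]$ and, on $I_\pm=\{|r\mp\pi/2|\le\pi/2-\eps^{1/4}\}$,
\[
|\Theta'|\ge q,\qquad (r-c_\pm)^2|\Theta'|\le w,\qquad |\Theta|\ge1-\eta\ \text{ where }|r-c_\pm|\ge w .
\]
For a function $\theta(b,r)$, with $b$ in a torus, let $w(b)\in(0,\infty]$ be the least $w$ for which $\theta(b,\cdot)$ is such a wave. The \emph{mass} of $\theta$ is $\mass=\int\big(1-(w(b)/w_*)^{1/2}\big)_+\,db$.
\end{definition}

For $q\le1$ and small $w$, the definition gives directly
\begin{equation}\label{eq:robust}
\begin{gathered}
w\ge(2\sup|\Theta'|)^{-1},\\
\|\tilde\Theta-\Theta\|_{C^1}\le\eps qw\ \Longrightarrow\ \tilde\Theta\text{ is an }\big(\eps,\tfrac q2,(1+C\eps)w\big)\text{-square wave}.
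\end{gathered}
\end{equation}
We will always have $q^{-1},\sup|\Theta'|\le P^{o(1)}$, so polynomially small errors are admissible in \eqref{eq:robust}.

\begin{definition}
A \emph{layered datum} consists of $v_0(x_h)$, $\omega_1(x_h,s_1)$, $\theta(x_h,s_1)$ and a phase $\varphi_1(x_h)$. We require that $v_0,\omega_1,\theta$ and $\varphi_1-\Lambda_1y$ be trigonometric polynomials of degree at most $\Lambda_0$ in $x_h$ and $P$ in $s_1$, that $\dv v_0=0$, $\int\omega_1ds_1=0$, $\iint\theta=0$, and that
\begin{gather*}
|v_0|+|\nabla\Delta_h^{-1}\det\nabla v_0|\le P,\qquad|\nabla v_0|\le A^{-9J}S_1,\qquad|\omega_1|\le S_1,\\
|\nabla\varphi_1-\Lambda_1e_2|\le\Lambda_1/T_1,\qquad|\theta|+|\partial_{s_1}\theta|\le Q .
\end{gather*}
Its velocity is $\big(v_0+\nabla^\perp\Delta_h^{-1}[\omega_1(\cdot,\varphi_1)],\ \theta(\cdot,\varphi_1)\big)$. Its mass is that of $\theta$, with $q=1/Q$.
\end{definition}

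A cycle occupies a time interval $[1-t_*,1]$, with $t_*\le A^{2J}/S_1$, and a slab $|z|\le h$, with $1\le h<\pi$. On the slab the frame is
\[
\gamma=\big(\sigma+\Gamma(t)\zeta(z)\big)z,\qquad|\sigma|\le\Lambda_1^{-1/2},
\]
where $\sigma$ is constant and the cutoff $\zeta$ equals $1$ for $|z|\le h-2\eps$ and $0$ for $|z|\ge h-\eps$. We put $h'=h-(J+3)\eps$.

\begin{proposition}\label{prop:cycle}
Take a layered datum of mass $\mass$ and an ordinary or terminal viscosity. There is a smooth $\Gamma$, depending only on $K,P,\Lambda_1$ and the type of viscosity, which vanishes for $t\le1-t_*$, is constant for $t\ge1-2t_*'$, and satisfies $|\Gamma|\le\Lambda_1^{-3/5}$ and $|\Gamma_t|\le\Lambda_1^{-1/4}$. There is also a solution $(u,p,f)$ of \eqref{eq:frame} on the slab, up to negligible errors, with the following properties.
\begin{enumerate}
\item It starts from the velocity of the datum and is smooth except at no more than $J$ times, fixed by the parameters, in $[1-t_*,1-2t_*')$. At these times $u$ jumps by a seed, supported in $|z|\le h-2\eps$, of $C^k$ norm at most $C_{k,K}\Lambda_1^{2k-100K}$.
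\item Each derivative of $u,\nabla_3p,f$ is bounded by a power of $P$, and the horizontal mean of $\theta$ is negligible. The force \eqref{eq:F} satisfies $\|F(t)\|_{C^k}\le C_{k,K}A^{C(L+k)}$.
\item The solution is independent of $z$, and $F=0$, on $\{|z|\ge h-\eps\}$ and on $\{|z|\le h',\ t\ge1-2t_*'\}$.
\item If $\nu$ is ordinary, then $t_*'|\nabla v|\le1$. On $|z|\le h'$, after exchanging $x$ and $y$, the field $u(1-t_*')$ differs negligibly from the velocity of a layered datum for the primed parameters, of mass at least $(1-C\eps^{1/4})\mass-P^{-1}$.
\item If $\nu$ is terminal, then $2\nu\int_{1-t_*}^1\int_{\T^2}|\partial_y\theta|^2\ge(1-\eta)^2\mass-o(1)$ for each $|z|\le h'$.
\item The suprema of $|v|$ and $|\theta|$, and those of $|v_0|$ and $|\theta|$ for the new datum, exceed those of the old datum by at most $P^{-1}$.
\end{enumerate}
\end{proposition}

\section{One step of the cascade}\label{sec:step}

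The lemmas in this section are proved in the appendices.

\subsection{Profiles}

A \emph{profile} is a function $H(t,a,z,s_1,\dots,s_l)$ with $a\in\T^2$ and $s_m\in\T$. Suppose we are given diffeomorphisms $X(t,\cdot,z)$ of $\T^2$ and $\T$-valued phases $\varphi_m(t,a,z,s_1,\dots,s_{m-1})$. A profile then defines a function of $(t,x_h,z)$ through the substitutions $a=X^{-1}(x_h)$ and $s_m=\varphi_m$. We write $\dot H,\nabla_aH,d_zH,\partial_{s_m}H$ for the partial derivatives of the profile. The physical derivatives $\partial\in\{\partial_t,\partial_x,\partial_y,\partial_z\}$ act on profiles by the recursive formula
\begin{equation}\label{eq:chain}
\begin{gathered}
\partial=\partial^0+\sum_m(\partial\varphi_m)\partial_{s_m},\\
\nabla^0=(\nabla_aX)^{-\mathsf T}\nabla_a,\qquad\partial_z^0=d_z-d_zX\cdot\nabla^0,\qquad\partial_t^0H=\dot H-\dot X\cdot\nabla^0H .
\end{gathered}
\end{equation}
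They commute, being the coordinate derivatives in the variables $(t,x_h,z,s_m-\varphi_m)$.

We decompose $H=\sum_mH_m$ into \emph{levels}. Here $H_0$ does not depend on any $s_m$, while for $m\ge1$ the part $H_m$ depends only on $t,a,z,s_1,\dots,s_m$ and has zero mean in $s_m$. The operators \eqref{eq:chain} preserve levels. We write $H_{\le n}$, $H_{[m,n]}$ and so on for partial sums.

In step $n$ we give the derivatives the following \emph{weights}:
\[
\begin{array}{c|ccccc}
\text{variable}&t&a&z&s_m\ (m\le n)&s_{n+1}\\\hline
\text{weight}&\Lambda_1&P^{2n}\Lambda_0&P^{2n}&P^{1+2(n-m)}&P
\end{array}
\]
We write $H\lesssim M$ if every partial derivative of $H$ is bounded by $P^{o(1)}M$ times the product of the corresponding weights. We write $H=O(M)$ if $H\lesssim P^CM$. We write $H=O_1(M)$ if $H_m=O(M/\Lambda_m)$ for $m\ge1$ and $H_0=O(M/\Lambda_1)$. An operator \emph{costs} $M$ if it multiplies such bounds by $M$. The bound $M$ may depend on $t$, and profiles need only be smooth on each of finitely many time intervals. By Bernstein's inequality, the bounds on a layered datum hold in the sense of $\lesssim$ with the weights of step $0$.

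All equations in this section are understood modulo negligible profiles. We solve them with the following two lemmas.

\begin{lemma}\label{lem:fixed}
Let $\mathcal N=(\mathcal N_1,\dots,\mathcal N_l)$, $l\le C$, be defined on the tuples of profiles $V=(V_1,\dots,V_l)\lesssim A^{-1/2}$. Suppose that $\mathcal N(0)=O(A^{-1})$, and that $\mathcal N_i$ is Lipschitz with constant $O(1)$ in $V_1,\dots,V_{i-1}$ and constant $O(A^{-1/2})$ in the other variables. Then $V=\mathcal N(V)$ has a solution $V=O(A^{-1})$, which is the limit of the iterates of $0$.
\end{lemma}

\begin{lemma}\label{lem:mult}
Suppose $\nabla_aX-I\lesssim A^{-1}$. A Fourier multiplier in $x_h$ whose symbol satisfies $|\partial^\alpha m(\xi)|\le C_\alpha M(1+|\xi|)^{-|\alpha|}$ costs $M$ on level $0$. With the same bound, it depends in a Lipschitz way on $\nabla_aX$.
\end{lemma}

On a level $m\ge1$ the Laplacian has a local inverse. Suppose that $\nabla\varphi_m\lesssim M$, that $|\nabla\varphi_m|\ge P^{-o(1)}M$ on a closed set $\K_m$ of points $(a,z,s_1,\dots,s_{m-1})$, and that $\nabla-\nabla\varphi_m\partial_{s_m}$ costs $O(M/A)$. Then, on level $m$ profiles supported in $\K_m$, a Neumann series gives
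\begin{equation}\label{eq:inv}
\Delta_h^{-1}=|\nabla\varphi_m|^{-2}\partial_{s_m}^{-2}+O(A^{-1}M^{-2}),
\end{equation}
and this operator does not enlarge supports in these variables. In particular, such a profile is a Laplacian, so
\begin{equation}\label{eq:equi}
\text{the physical function defined by such a profile has negligible horizontal mean.}
\end{equation}

\subsection{The profile equations}

The unknowns are $X$, the phases, $\theta$, and vorticities $\omega_m$ of level $m\ge1$. At the start of the cycle $X$ is the identity. We define
\[
v_0=\dot X,\qquad v_m=\nabla^\perp\Delta_h^{-1}\omega_m-\nabla\Delta_h^{-1}\partial_z\theta_m\quad(m\ge1),\qquad\omega=\curl v .
\]
Each phase is transported by the coarser levels:
\begin{equation}\label{eq:phase}
(\partial_t+v_{<m}\cdot\nabla)\varphi_m=0 .
\end{equation}
Thus $\dot\varphi_1=0$, and
\begin{equation}\label{eq:D}
DH=\dot H+v_{\ge1}\cdot\nabla^0H+\sum_m(v_{\ge m}\cdot\nabla\varphi_m)\partial_{s_m}H+\theta\partial_zH .
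\end{equation}

Let $\E H$ be the mean of $H_0$ in $x_h$. Let $\Pi H$ be a smooth Fourier truncation of $H_0$ in $x_h$, with symbol $1$ for $|\xi|\le A$ and $0$ for $|\xi|\ge2A$. We define $p$, with $\E p=0$, and $f$ by
\begin{align}
\big(\Delta_h+\partial_z^2(1-\Pi)\big)p&=2\det\nabla v+\dv(\theta g+E_h-2\theta\partial_zv)+(1-\E)\partial_z\big(E_3-\partial_z(\theta^2)\big),\label{eq:p}\\
f&=\partial_z\Pi p+\E\big(\partial_z(\theta^2)-E_3\big).\label{eq:f}
\end{align}
This choice of $f$ makes the pressure local in $z$. Besides \eqref{eq:phase}, we impose three parts of \eqref{eq:frame}: the vertical equation, level $0$ of the horizontal equation, and the levels $m\ge1$ of its curl. The curl reads
\begin{equation}\label{eq:vort}
D\omega=g^y\partial_x\theta-g^x\partial_y\theta+\nu\Delta\omega-\omega\dv v-\nabla^\perp\theta\cdot\partial_zv+\curl E_h .
\end{equation}
Proposition~\ref{prop:rem}(d) shows that the rest of \eqref{eq:frame} follows.

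At the start of step $n$ there are $n$ phases. We assume the following, with the weights of step $n-1$.
\begin{itemize}
\item[(H1)] $\nabla_aX-I=O(A^{-6J})$, $\nabla_av_0=O(A^{-8J}S_n)$, $d_zv_0\lesssim A^C/S_1$ and $d_zX\lesssim A^C/S_1^2$. Moreover $v_0\lesssim P$, and $\det\nabla_av_0$ is the $a$-divergence of a field $\lesssim P$.
\item[(H2)] $\omega_m=O(S_n)$ for $1\le m\le n$, and $\theta,\ \partial_{s_n}\theta\lesssim1$. Moreover $\dv_3u=0$ and $\E\theta=0$.
\item[(H3)] $\varphi_m=\lambda_{m-1}a_1+\Lambda_m\Phi_m$ with $\Phi_m=O_1(1)$, for $2\le m\le n$.
\item[(H4)] $k_m:=\partial_y\varphi_m\lesssim\Lambda_m$. There are closed sets $\K_m\subset\K_{m-1}\times\T$ that support the level $m$ parts of all unknowns and on which $|k_m|\ge P^{-o(1)}\Lambda_m$.
\item[(H5)] The unknowns are independent of $z$ on $|z|\le h-(n+1)\eps$ and on $|z|\ge h-\eps$.
\end{itemize}
A layered datum satisfies these for $n=1$, with $\K_1$ the whole space.

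During step $n$ we abbreviate $T=T_n$, $\Lambda=\Lambda_n$, $\lambda=\lambda_n$, $r=s_n$ and $s=s_{n+1}$. We denote the new level $n+1$ by $*$ and write its phase as
\[
\varphi_*=\lambda(a_1-Y).
\]
The superscript ``in'' marks the value at the start of the current stage.

A stage has a duration $\tau$ and a rate $S$, with $S\tau\le2T/A$ and $g\lesssim A^5S^2/\Lambda$. In each stage we write down a \emph{model} and solve for the deviation from it, measured in a \emph{unit} attached to each unknown. In both stages the model keeps $v_0$ and $\Phi_m$ at their initial values. The common units are
\[
v_0:\ A^2\tau,\qquad\nabla_av_0:\ A^{-8J}S,\qquad\Phi_m:\ 1,\qquad\omega_m\ (m\le n):\ S,\qquad\theta_{\le n}:\ 1 .
\]
The deviations of $\Phi_m$ and $Y$ are measured level by level, as in $O_1$. The \emph{ball} consists of the deviations that are $\lesssim A^{-1/2}$ units and have the supports in (H4). In both stages we will check that, on the ball, \eqref{eq:inv} holds on level $*$ with $\lambda\le M\le A^C\Lambda_1$, and that
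\begin{equation}\label{eq:new}
v_*=O(S/\Lambda),\qquad\nabla v_*=O(S\lambda/\Lambda).
\end{equation}

A term in the evolution equation of an unknown is a \emph{remainder} if, on the ball, its time integral has size and Lipschitz constant $O(A^{-1})$ in these units. Each bound below is a product of bounds for factors, where every unknown is allowed at least the size of its unit. Replacing one factor by a difference therefore gives the Lipschitz bound, and we record only the sizes.

\begin{proposition}\label{prop:rem}
In either stage the following hold on the ball.
\begin{enumerate}
\item[(a)] On a level $1\le m\le n$, the operators $\partial_x$, $\partial_y$ and $\partial_y-k_m\partial_{s_m}$ cost $O(\Lambda_m/T)$, $O(\Lambda_m)$ and $O(\Lambda_{m-1})$. Moreover
\begin{equation}\label{eq:vm}
v_m^x=-k_m^{-1}\partial_{s_m}^{-1}\omega_m+O\big(S/(A\Lambda_m)\big),\qquad v_m^y=O\big(S/(T\Lambda_m)\big).
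\end{equation}
The operators $v_j\cdot\nabla^0$ and $(v_j\cdot\nabla\varphi_m)\partial_{s_m}$, for $1\le m\le j\le n$, cost $O(S/T)$, both for $O$ and for $O_1$ bounds.
\item[(b)] The right-hand sides of the equations for $v_0$ and $\Phi_m$ are remainders, and $f=O(1)$.
\item[(c)] In \eqref{eq:vort} and in the equation for $\theta$, all terms containing $\partial_z$, $\dv v$, $p$, $f$, $E$ or $\nu$ are remainders. The only exception is $\nu|\nabla\varphi_*|^2\partial_s^2$, in the shear stage of step $J-1$, when $\nu$ is terminal.
\item[(d)] A solution of the profile equations solves \eqref{eq:frame} and has $\E\theta=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Horizontal derivatives.} We claim that $\nabla\varphi_m=(O(\Lambda_m/T),O(\Lambda_m))$. For $m=1$ this follows from the datum and from $\nabla_aX-I=O(A^{-6J})$, which persists on the ball. If the claim holds below $m$, then \eqref{eq:chain} gives the costs in (a) on the levels below $m$. Hence $\nabla\Phi_m=(O(1/T),O(1))$. Since $\lambda_{m-1}=\Lambda_m/T_m\le\Lambda_m/T$, the claim follows for $m$. The deviation of $k_m$ is $O(A^{-1/2}\Lambda_m)$, so \eqref{eq:inv} applies with $M=\Lambda_m$.

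\emph{Vertical derivatives.} On the ball $d_zv_0\lesssim A^C/S_1$ and $d_zX\lesssim A^C/S_1^2$, while $d_z\varphi_m,\partial_{s_j}\varphi_m\lesssim A^C$ for every phase. By \eqref{eq:chain},
\begin{equation}\label{eq:z}
\partial_z\text{ costs }A^C\Lambda_1/S_1^2,\qquad\partial_zv\lesssim A^C/S_1 .
\end{equation}
Compared with the rate $S_1$, the first bound gains the factor $A^C\Lambda_1/S_1^3$. By \eqref{eq:hier}, this beats any absolute power of $A$. In particular, the potential part of $v_m$ contributes only to error terms on every level $m\ge1$, and \eqref{eq:vm} follows from \eqref{eq:inv}. On level $0$ we also have, from \eqref{eq:chain},
\begin{equation}\label{eq:zz}
\nabla^iH\lesssim M_i\ \ (0\le i\le l)\quad\Longrightarrow\quad\partial_z^lH=O\Big(\sum_{i\le l}(A^CS_1^{-2})^iM_i\Big),\qquad l=1,2 .
\end{equation}

\emph{Transport.} For $m\le j\le n$, \eqref{eq:vm} gives $v_j\cdot\nabla\varphi_m=O(S\Lambda_m/(T\Lambda_j))$. If $H=O_1(1)$, then $\partial_{s_m}H$ has only levels $l\ge m$. The product of $v_j\cdot\nabla\varphi_m$ and $\partial_{s_m}H_l$ has levels at most $\max(j,l)$ and size $O(S/(T\Lambda_{\max(j,l)}))$. The same argument applies to $v_j\cdot\nabla^0$, because $\Lambda_0\le\Lambda_1/T$. This proves (a). With \eqref{eq:phase} and $\lambda_{m-1}\le\Lambda_m/T$, it gives $\dot\Phi_m=O_1(S/T)$, which is a remainder.

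\emph{Pressure.} We have $\gamma_z\lesssim\Lambda_1^{-1/2}$, $\gamma_{zz}\lesssim A^CS_1/\Lambda_1$ and $\nu\le A^CS_1/\Lambda_1^2$. Apply $\Delta_h^{-1}$ to \eqref{eq:p} and move the terms of $E$ that contain $p$ to the left. The operator on the left is then $1+O(A^{-1})$. On level $0$ this follows from \eqref{eq:zz} and Lemma~\ref{lem:mult}, since $(1-\Pi)\Delta_h^{-1}$ costs $A^{-2}$. On the other levels it follows from \eqref{eq:inv} and \eqref{eq:z}. The operator preserves levels and commutes with $\nabla$. We invert it by a Neumann series, so it suffices to estimate the other terms.

The right side of \eqref{eq:p} is $\lesssim A^CS_1^2$. Hence $p_m\lesssim A^CS_1^2/\Lambda_1^2$ for $m\ge1$. For level $0$, note that products of different levels have no level $0$ part and that a Jacobian determinant is a divergence. By \eqref{eq:vm} and \eqref{eq:new},
\[
(\det\nabla v)_0=\det\nabla v_0+\dv O(AS^2/\Lambda_1).
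\]
Since $\dv$ costs $O(\Lambda_0)$ on level $0$, Lemma~\ref{lem:mult} and \eqref{eq:z} give
\begin{equation}\label{eq:p2}
\nabla^2p_0=O(A^{-11J}S^2).
\end{equation}

We claim that also $\nabla p_0=O(1)$. The difference $\det\nabla_av_0-\det\nabla_av_0^\ini$ is the $a$-divergence of a field of size $O(A^2\tau\cdot A^{-8J}S)=O(A^{-1})$. By (H1) and Piola's identity, $\det\nabla v_0=\dv O(1)$. The field $\theta g+E_h-2\theta\partial_zv$ is $O(1)$ by \eqref{eq:hier}. For the last term of \eqref{eq:p}, we apply \eqref{eq:zz} to $\nabla\Delta_h^{-1}(1-\E)(\theta^2)_0$, with $M_0=M_1=1$ and $M_2=P^C\Lambda_0$, and argue likewise for $E_3$. The claim follows. By \eqref{eq:zz} we then have $\partial_zp=O(1)$ and $f=O(1)$.

\emph{The equation for $v_0$.} Since $\dv_3u_{\ge1}=0$, it reads
\[
\dot v_0=-\nabla p_0-\theta_0\partial_zv_0-\dv_3(u_{\ge1}\otimes v_{\ge1})_0+\theta_0g+\nu\Delta v_0+(E_h)_0 .
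\]
By the preceding bounds, $\dot v_0=O(1)$ and $\nabla\dot v_0=O(A^{-11J}S^2)$. As $S\tau\le A^{2J}$, this proves (b).

\emph{The other remainders.} By \eqref{eq:z} and the bounds on $p$, the terms containing $\partial_z,p,f$ or $E$ are $\lesssim A^C\Lambda_1/S_1^2$ in the equation for $\theta$, and $\lesssim A^C\Lambda_1/S_1$ in \eqref{eq:vort}. They are remainders by \eqref{eq:hier}. So is $\omega\dv v_0$, because $\tau\nabla v_0=O(A^{-6J})$.

For the viscous terms, an ordinary $\nu$ satisfies $\nu\tau\Lambda_{J+1}^2\le A^{-J}$. With a terminal $\nu$ we stop after step $J-1$. In step $n\le J-1$ we have $\nu\tau\le2PA^{3(J-1-n)}\Lambda_J^{-2}$. Gradients cost $O(\Lambda_{n+1})$, and in fact $O(A\Lambda_n)$ apart from the term $\nabla\varphi_*\partial_s$ in the shear stage. Since $\Lambda_{n+1}\ge A^J\Lambda_n$, only the stated exception remains.

In part of the roll stage the units on level $*$ will be very small. The argument is unaffected, because the level $*$ part of any term contains a factor of level $*$, and all such factors are scaled down together, up to a factor $A^2$. This proves (c).

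\emph{Consistency.} The divergence $d=\dv_3u$ has level $0$, and
\[
\operatorname{tr}(\nabla_3u)^2=-2\det\nabla v+2\dv(\theta\partial_zv)+\partial_z^2(\theta^2)+d^2-2\partial_z(\theta d).
\]
By \eqref{eq:p} and \eqref{eq:f}, the residual $R$ of the momentum equation in \eqref{eq:frame} satisfies
\[
\dv_3R=Dd-\nu\Delta d+d^2-2\partial_z(\theta d).
\]
The profile equations say that $R$ is horizontal and curl-free, and that $R_0=0$. Take level $0$ of the last display and integrate in time. This shows that $d\lesssim M$ implies $d=O(M/A)$, so $d=0$. Then $\Delta_hR=0$, and $R=0$ by \eqref{eq:inv}. Finally, the mean of the vertical equation and \eqref{eq:f} give $\partial_t\E\theta=0$.
\end{proof}

All the operations above, and the linear solution operators below, are local in $z$ and involve $\gamma$ only through $\gamma_z$ and its derivatives. The solution is therefore independent of $z$ on any interval on which the data, the model and $\gamma_z$ are. This propagates (H5). The proof of (b) propagates (H1).

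\subsection{The roll stage}

We write $\{\Psi,H\}=\Psi_sH_r-\Psi_rH_s$, and $\langle\cdot\rangle$ for the mean in $s$. Every stream function $\Psi=\chi(r)\sin s$ satisfies $\{\Psi,\Psi_{ss}\}=0$, so it is a steady hydrostatic flow. The next lemma selects $\chi$. Its part (a) will produce the shear, and its part (b) will preserve the mass.

\begin{lemma}\label{lem:rolls}
There is an absolute $C_*$ with the following property. For small $\eps$ there is a smooth family $\chi_\kappa(r)\ge0$, $\kappa\in[0,1]$, supported in $|r|\le\pi/2-2\eps^{1/4}$, with $\chi_0=0$ and with derivatives of order $k$ in $(\kappa,r)$ bounded by $C_k\eps^{-C_k}$. Let $\Theta$ be an $(\eps,q,w)$-square wave with $q\le1$ and $w\le2w_*$. Let $|\tilde c_\pm-c_\pm|\le10w_*$ and $\chi=\sum_\pm\chi_\kappa(\cdot-\tilde c_\pm)$. Let $\tilde\Theta(r,s)$ be the solution at time $1$ of $H_t+\{\chi\sin s,H\}=0$ with $H(0)=\Theta(r)$. Then:
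\begin{enumerate}
\item[(a)] $|\partial_r\langle\tilde\Theta\rangle|\ge q\exp(-\eps^{-C})$ on $\supp\chi$.
\item[(b)] If $\kappa=1$, there are a set $B\subset\T$ with $|B|\ge1-C\eps^{1/4}$ and a function $\beta$ with $\int_B\beta^{1/2}\le0.97$, such that $\tilde\Theta(r,\cdot)$ is an $(\eps/2,\eps q,\beta(r)w)$-square wave for each $r\in B$.
\end{enumerate}
\end{lemma}

Let $b=(a,s_1,\dots,s_{n-1})$ and $q_n=(\eps/8)^{n-1}/Q$. Let $\mass_n$ be the mass of $\theta^\ini(b,r)$ at $z=0$, with $q=q_n$, and put $\mathcal G=\{w(b)\le w_*\}$. We measure distances in $b$ after multiplying each coordinate by its weight in step $n-1$.

By (H2) and \eqref{eq:robust}, there is a radius $\delta=P^{-o(1)}$ such that $\theta^\ini(b,\cdot)$ is an $(\eps,q_n/2,2w_*)$-square wave on the $4\delta$-neighbourhood of $\mathcal G$. We may also arrange that its zeros in $I_\pm$ move by at most $w_*$ over distances $4\delta$ there. We mollify these zeros at scale $\delta$ to obtain $\tilde c_\pm(b)$. To obtain $\kappa(b,z)$, we mollify the indicator of the $\delta$-neighbourhood of $\mathcal G$ at scale $\delta$. We then multiply by a cutoff equal to $1$ for $|z|\le h-(n+2)\eps$ and $0$ for $|z|\ge h-(n+1)\eps$.

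Lemma~\ref{lem:rolls} now defines $\chi(b,z,r)\lesssim1$. This bound holds with the weights of step $n-1$ in $(b,z)$ and with weight $1$ in $r$. We put
\[
\Psi^0=\chi\sin s,\qquad\K_{n+1}=\supp\chi,\qquad k=k_n^\ini,\qquad G=\partial_r\theta^\ini .
\]
On $\K_{n+1}$ we have $|G|\ge q_n/2$. In particular $\K_{n+1}\subset\K_n\times\T$.

\begin{lemma}\label{lem:linear}
On $0\le t\le1$, each of the following problems has a linear solution operator of cost $O(1)$ in its source and data:
\begin{enumerate}
\item[(i)] $H_t+\{\Psi^0,H\}=R$, with $H(0)$ given;
\item[(ii)] $H_{sst}+\{\Psi^0,H_{ss}+H\}=R$, with $H(0)$ given, on functions of zero mean in $s$;
\item[(iii)] $H_{tt}+\frac12\partial_r(\chi^2\partial_rH)=R$, with $H_t(0)$ given and $H(1)=0$.
\end{enumerate}
These operators are local in $(b,z)$. In (i) and (ii), level $*$ remains supported in $\K_{n+1}$ if this holds for the source and the data.
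\end{lemma}

Problem (iii) describes a sideways buckling of the rolls. It is elliptic in $(t,r)$, so its Cauchy problem is ill posed. We avoid that problem by prescribing the new phase at the \emph{end} of the stage.

\begin{proposition}\label{prop:roll}
Let $S=AS_n$. After a seed is added, the profile equations have a solution for a time $\tau\le2/S$ that preserves (H1)--(H4), with $S$ in place of $S_n$. At the end of the stage,
\[
Y=0,\qquad\omega_*=O(S\lambda/\Lambda),\qquad\theta=\tilde\Theta+O(A^{-1}),
\]
where $\tilde\Theta$ is the transport of $\theta^\ini$ by $\Psi^0$ for unit time. Throughout the stage $\dot Y=O_1(S)$.
\end{proposition}

\begin{proof}
\emph{The model.} Let $N=10^7K^2$. The stage begins with an amplification period made of $N$ pairs of intervals. Each pair consists of a \emph{drift} of length $(AS)^{-1}$, on which $g=0$, and a \emph{pulse} of length $(A^3S)^{-1}$. On a pulse, $g$ is parallel to $e_2$ and is a smooth bump in time, with $\int g^y\,dt=A^2S/\Lambda$ where $\zeta=1$. The stage ends with a \emph{turn} of length $S^{-1}$, on which $g=0$. This prescribes $\Gamma$.

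We define $\Psi$, of level $*$, by $\omega_*=S(\lambda/k)\Psi_{ss}$. In the model, $\omega_m=0$ for $m\le n$ and $Y=0$, and the unit of $Y$ is $1$. The initial deviation of $\omega_m$ is then $O(A^{-1})$ units.

On the turn, the model has $\Psi=\Psi^0$, and its $\theta$ is transported from $\theta^\ini$ by $S\Psi^0$. Both units are $1$. During the amplification, the model has $\theta_{\le n}=\theta^\ini$. For $0\le i<N$ put
\[
\Psi^{(i)}=(-AGk/\Lambda)^{i-N}\Psi^0\lesssim A^{i-N}.
\]
With $t$ measured from the start of each interval, the rest of the model and its units are as follows:
\[
\begin{array}{c|cc|cc}
&\Psi_s&\theta_*&\text{unit of }\Psi&\text{unit of }\theta_*\\\hline
\text{drift }i&\Psi^{(i)}_s&-StG\Psi^{(i)}_s&A^{i-N}&A^{i-N-1}\\
\text{pulse }i&(k/S)\,\theta_*\int_0^tg^y&-A^{-1}G\Psi^{(i)}_s&A^{i+1-N}&A^{i-N-1}
\end{array}
\]
Pulse $i$ ends with $\Psi=\Psi^{(i+1)}$, and the last pulse ends with $\Psi^0$. Hence the model jumps by $\lesssim A^{-1}$ new units at each junction. We require the true solution to be continuous, so these jumps enter as data for the deviation. The solution starts from the seed $\Psi=\Psi^{(0)}$, $\theta_*=0$. Note that $A^{-N}\le\Lambda_1^{-100K}$.

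\emph{The equations.} Let $W=\sum_{m=1}^nk_m\partial_{s_m}Y_m$ be the tilt of the rolls. By Proposition~\ref{prop:rem}(a),
\[
\nabla\varphi_*=\lambda\big(1+O(T^{-1}),\ -W+O(T^{-1})\big).
\]
So \eqref{eq:inv} holds on level $*$ with $M=\lambda$. Write $\approx$ for equality up to three kinds of terms: those of relative size $O(A^{-1})$, those at least quadratic in the deviations, and those containing the deviation of some $k_m$. Then
\[
\Delta_h^{-1}\omega_*\approx\frac{S\Psi}{k\lambda},\qquad v_*\approx\frac Sk\Psi_s\,(W,1),\qquad v_*\cdot\nabla\varphi_n\approx S\Psi_s,\qquad v_*\cdot\nabla\varphi_*\approx-S\Psi_r .
\]
For the last formula, note that the part $\nabla^\perp\varphi_*\partial_s$ of $\nabla^\perp$ is exactly orthogonal to $\nabla\varphi_*$. In particular \eqref{eq:new} holds. The other terms of \eqref{eq:D} that contain $v_*$ cost $O(S\Lambda_{n-1}/\Lambda)$. Using Proposition~\ref{prop:rem}, we obtain, up to remainders,
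\begin{equation}\label{eq:cell}
\dot\theta+S\{\Psi,\theta\}\approx0,\qquad\dot\Psi_{ss}+S\{\Psi,\Psi_{ss}\}\approx(k/S)\,g^y\,\partial_s\theta_* .
\end{equation}
Here $v_*\cdot\nabla\omega_{\le n}$ is a remainder because $\Lambda/\lambda\le A^{-1}$.

On the levels $m\le n$, the buoyancy is $g^y\partial_x\theta_m=O(A^5S^2/T)$, which is a remainder. Up to terms containing $\partial_z$, the new level enters these equations through
\[
-\curl\dv\langle v_*\otimes v_*\rangle=k_n^2\partial_r^2\langle v_*^xv_*^y\rangle+O(S^2/T),
\]
where we used Proposition~\ref{prop:rem}(a). Together with \eqref{eq:phase} and \eqref{eq:vm}, this gives, up to remainders,
\begin{equation}\label{eq:mean}
\begin{gathered}
\dot\omega_n\approx S^2\partial_r^2\big(W\langle\Psi_s^2\rangle\big),\qquad\dot\omega_m=0\quad(1\le m<n),\\
\dot Y_m\approx-k_m^{-1}\partial_{s_m}^{-1}\omega_m\quad(1\le m\le n),\qquad\dot Y_0=0 .
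\end{gathered}
\end{equation}

\emph{The fixed point.} We solve for the deviations in the following order.
\begin{enumerate}
\item The unknowns $v_0$, $\Phi_m$, the $\omega_m$ with $m<n$, and $\theta_{\le n}$ during the amplification. Their equations contain only remainders.
\item The $Y_m$ with $m<n$, by integrating backward from $Y_m=0$.
\item The pair $(\omega_n,Y_n)$. The amplification lasts $\lesssim(AS)^{-1}$, so there $\dot\omega_n$ is a remainder. On the turn $W\langle\Psi_s^2\rangle\approx W\chi^2/2$. After subtracting the backward time integral of the source in the equation for $Y_n$, \eqref{eq:mean} becomes problem (iii) for $kY_n$ in the time $St$. The $Y_m$ with $m<n$ appear in its source. We then continue $Y_n$ backward through the amplification.
\item The pair $(\Psi,\theta_*)$ during the amplification. The brackets of two level $*$ terms are remainders, since the intervals are short. The linear part of \eqref{eq:cell} is $\dot\theta_*=-SG\Psi_s$ and $\dot\Psi_s=(k/S)g^y\theta_*$, and on a pulse the right side of the first equation is a remainder. In the given units, the solution operator for $(\Psi_s,\theta_*)$ on each interval, and the passage to the next interval, cost $1$. Since $N$ does not depend on $P$, their composition also costs $1$.
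\item The unknown $\Psi$ on the turn, by problem (ii).
\item The unknown $\theta$ on the turn, by problem (i).
\end{enumerate}
Every term outside these linear problems is a remainder, is at least quadratic in the deviations, or depends only on earlier unknowns with Lipschitz constant $O(1)$. Lemmas~\ref{lem:fixed} and~\ref{lem:linear} give a solution whose deviation is $O(A^{-1})$ units. The conclusions follow from the model.
\end{proof}

The flow of $\Psi^0$ has Lipschitz constant at most $\exp(\eps^{-C})$ in $(r,s)$. So at the end of the stage $\theta,\partial_r\theta,\partial_s\theta\lesssim1$, and
\begin{equation}\label{eq:slope}
\sup|\partial_s\theta|\le\exp(\eps^{-C})\sup|G|+1,\qquad|\partial_r\theta_n|\ge P^{-o(1)}\ \text{ on }\K_{n+1},
\end{equation}
where the second bound is Lemma~\ref{lem:rolls}(a).

At $z=0$ we have $\kappa=1$ on $\mathcal G$. For $b\in\mathcal G$, Lemma~\ref{lem:rolls}(b) gives
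\[
\int_B\Big(1-\big(1.02\,\beta\,w(b)/w_*\big)^{1/2}\Big)dr\ge|B|\Big(1-\big(w(b)/w_*\big)^{1/2}\Big).
\]
Combining this with \eqref{eq:robust}, we find
\begin{equation}\label{eq:mass}
\mass_{n+1}\ge(1-C\eps^{1/4})\mass_n .
\end{equation}
This estimate has room to spare. It survives further errors $O(A^{-1})$ in $\theta$, the replacement of $\eps$ by any number in $[\eps/2,\eps]$ in the definition of a square wave, and a factor $1.01$ in $w/w_*$.

\subsection{The shear stage}

Now $n<J$, so that $\lambda=A\Lambda$.

\begin{proposition}\label{prop:shear}
Let $S=S_{n+1}$ and $T_{n+1}\le S\tau\le2T_{n+1}$. The solution continues for a time $\tau$. Unless $\nu$ is terminal and $n=J-1$, we have $\theta=\theta^\ini+O(A^{-1})$, and (H1)--(H5) hold for $n+1$ at the end. In the remaining case, at $z=0$,
\begin{equation}\label{eq:diss}
2\nu\int_0^\tau\!\!\int_{\T^2}|\partial_y\theta|^2\ge(1-\eta)^2\mass_J-o(1).
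\end{equation}
\end{proposition}

\begin{proof}
\emph{The model.} We measure $t$ from the start of the stage. We apply one pulse of $g$ parallel to $e_1$, on $[0,(A^2S)^{-1}]$, with $\int g^x\,dt=S/\Lambda$ where $\zeta=1$. Let $\iota=\int_0^tg^x$, and freeze the $k_m$ at their initial values. The model is
\begin{gather*}
\theta_{\le n}=\theta_{\le n}^\ini,\qquad\omega_m=-\iota\,k_m\partial_{s_m}\theta_m^\ini\quad(m\le n),\qquad Y=\theta^\ini_{[1,n]}\int_0^t\iota,\\
\dot\theta_*=\mu\,\partial_s^2\theta_*,\qquad\dot\omega_*=\mu\,\partial_s^2\omega_*-g^xk_n\partial_r\theta_* ,
\end{gather*}
with the given initial values of $\theta_*$ and $\omega_*$. Here $\mu=0$, except in the terminal case, where
\[
\mu=\nu\lambda^2(1+W^2),\qquad W=k_n\,\partial_r\theta_n^\ini\int_0^t\iota .
\]
The units of $\theta_*$, $\omega_*$ and $Y$ are $1$, $S$ and $A^{-2}+St$. The rate is $A$ times that of the roll stage. Hence $\omega_*^\ini=O(S)$, and the initial deviation of $\omega_m$, $m\le n$, is $O(A^{-1})$ units.

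\emph{Decay of the rolls.} On the ball,
\begin{equation}\label{eq:tilt}
\nabla\varphi_*=\lambda\Big(1+O(A^{-1}),\ -W+O\big(A^{-1/2}(A^{-2}+St)\big)\Big).
\end{equation}
By \eqref{eq:slope}, on $\K_{n+1}$ the quantity $1+|W|$ is comparable to $1+St$ up to a factor $P^{o(1)}$. So \eqref{eq:inv} holds with $M=\lambda(1+St)$, and
\[
\psi:=\Delta_h^{-1}\omega_*=O\big(S\lambda^{-2}(1+St)^{-2}\big).
\]
This gives \eqref{eq:new}. On level $*$, the operators $\partial_x$ and $\partial_y$ cost $O(\lambda)$ and $O(\lambda(1+St))$. Without their $\partial_s$ parts they cost $O(\Lambda/T)$ and $O(\Lambda)$. Since $St\le T$, for every $m\le n+1$ we get
\[
\nabla^\perp\psi\cdot\nabla\varphi_m=O\Big(\frac{S\Lambda}{\lambda(1+St)^2}\Big)=O\Big(\frac{S}{A(1+St)^2}\Big),
\]
whose time integral is $O(A^{-1})$. Also $v_*\cdot\nabla^0$ costs $O(S/T)$. All vorticities are $O(S)$, so every term of \eqref{eq:D} other than $\dot H$ is a remainder in the equations for $\omega$ and $\theta$.

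\emph{The fixed point.} During the pulse $\partial_y\varphi_*=O(\lambda A^{-2})=O(\Lambda/A)$. Thus, up to remainders, the buoyancy is $-g^xk_n\partial_r\theta_*$ on level $*$, and $-g^xk_m\partial_{s_m}\theta_m$ on level $m\le n$. By \eqref{eq:phase} and Proposition~\ref{prop:rem}(a),
\[
\dot Y=-\sum_{m=1}^nk_m^{-1}\partial_{s_m}^{-1}\omega_m+O_1(S/A).
\]
So the model solves the equations up to remainders. The system for the deviations is triangular in the order
\[
(v_0,\Phi_m,\theta_{\le n}),\qquad\omega_{[1,n]},\qquad Y,\qquad\theta_*,\qquad\omega_* .
\]
Its linear solution operators are time integration and, on level $*$, the propagator $\exp(\beta\partial_s^2)$ with $\beta=\int_{t'}^t\mu$. In the terminal case, on $\K_{n+1}$, the weighted derivatives of $\beta$ in $(b,z,r)$ are bounded by $P^{o(1)}\beta$. The operators $(\beta\partial_s^2)^l\exp(\beta\partial_s^2)$ are bounded on $L^\infty$ uniformly in $\beta$, so the propagator costs $1$. Time derivatives are read from the equation, using $\tau\mu\lesssim P$.

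Lemma~\ref{lem:fixed} now gives a solution with deviation $O(A^{-1})$ units. In particular \eqref{eq:tilt} holds with $A^{-1}$ in place of $A^{-1/2}$. Since $\lambda T_{n+1}=\Lambda_{n+1}$, the bound $Y=O_1(T_{n+1})$ and \eqref{eq:tilt} give (H3) and (H4) for the new phase. The other hypotheses follow from the model.

\emph{Dissipation.} In the terminal case $\int_0^\tau\mu\ge P^{1-o(1)}$ on $\K_{n+1}$. At $z=0$ the map $X$ preserves area. By \eqref{eq:equi}, we may therefore compute the left side of \eqref{eq:diss} by averaging over $a$ and all the $s_m$. The levels are orthogonal, and we keep only $\partial_y\theta_*=\partial_y\varphi_*\,\partial_s\theta_*+O(\Lambda)$. Up to $o(1)$, its contribution is the value in the model of
\[
2\int_0^\tau\|\mu^{1/2}\partial_s\theta_*\|_{L^2}^2\,dt=\|\theta_*^\ini\|_{L^2}^2-\|\theta_*(\tau)\|_{L^2}^2=\|\theta_*^\ini\|_{L^2}^2-o(1).
\]
A square wave with $w\le w_*$ has variance at least $(1-\eta)^2-o(1)$. The function $\theta^\ini(b,r,\cdot)$ is such a wave on a set of measure at least $\mass_J$. This proves \eqref{eq:diss}.
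\end{proof}

\section{Almost total dissipation}\label{sec:total}

We first assemble the steps into a cycle. At its end we merge all levels but the last into a new level $0$.

\begin{proof}[Proof of Proposition~\ref{prop:cycle}]
We perform both stages for $n=1,\dots,J-1$, with $\tau=T_{n+1}/S_{n+1}$ in the shear stage, followed by the roll stage for $n=J$. This defines $t_*$, and we let the last turn end at $t=1$. If $\nu$ is terminal, we omit the last roll stage and prolong the preceding shear stage to $t=1$. Note that $t_*'\le A^{-47J}/S_1$.

By construction $\Gamma^{(i)}\lesssim A^CS_1^{i+1}/\Lambda_1$ for $i\le2$. This gives the bounds on $\Gamma$, and $\gamma_{tt}\lesssim A^{C+3L}$. The function $f=O(1)$ has horizontal frequencies at most $2A$, so by \eqref{eq:chain} each of its spatial derivatives costs $O(A)$. Where the solution is independent of $z$ and $\gamma_{zz}=0$, \eqref{eq:f} gives $f=0$. With \eqref{eq:equi}, this proves items 1--3.

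The models obey the maximum principle for $\theta$. Also $\dot v_0=O(1)$ and $v_{\ge1}\lesssim A^CS_1/\Lambda_1$. This gives item 6. Item 5 follows from \eqref{eq:mass} and \eqref{eq:diss}.

For item 4 we work at $t=1-t_*'$ and $z=0$. We substitute $a=X^{-1}(x_h)$ and $s_m=\varphi_m$ for $m\le J$, and keep $s$ free. The new datum is $(v_{\le J},\omega_*,\theta,\varphi_*)$. Its derivatives in $x_h$ cost $O(\Lambda_J)$, while $\Lambda_0'\ge A^J\Lambda_J$. Its derivatives in $s$ cost $P$, while $P'\ge P^{1+1/K}$. Truncating the Fourier series at $\Lambda_0'$ and $P'$ is therefore a negligible change. So are the Leray projection of $v_{\le J}$ and the subtraction of the mean of $\theta$.

We now check the bounds in the definition of a layered datum. We have $\nabla v=O(A^{16J+1}S_1)$, whereas $S_1'\ge A^{50J}S_1$. This gives the bounds on the new $\nabla v_0$ and $\omega_1$, as well as $t_*'|\nabla v|\le1$. Since $Y(1)=0$ and $\dot Y=O_1(AS_J)$,
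\[
\nabla\varphi_*=\Lambda_1'\big(e_1+O(A^{-6J})\big),
\]
which suffices because $T_1'\le A^{3J}$. Next,
\[
\det\nabla v_{\le J}=\det\nabla v_0+\dv O(A^CS_1^2/\Lambda_1)
\]
is the divergence of a field bounded by $P^{1+o(1)}$. The operator $\nabla\Delta_h^{-1}\dv$ loses only a logarithm on this field, so the first bound holds with $P'$.

By \eqref{eq:slope}, the quantities $|\theta|+|\partial_s\theta|$ and $q_{J+1}^{-1}$ are at most $Q\exp(\eps^{-C})$. This is $o(Q')$, because $\log(Q'/Q)\ge\sqrt{\log P}/(3K)$.

It remains to transfer the mass from the variables $(a,s_1,\dots,s_J)$ to $x_h$. For $0<\alpha\le1$, take a cutoff $H_\alpha\lesssim1$ with values in $[0,1]$. We choose it equal to $1$ on $\{w\le\alpha w_*\}$, and supported so close to this set that \eqref{eq:robust} applies. Its support lies in $\K_{J+1}$. By \eqref{eq:equi}, its physical mean is at least $|\{w\le\alpha w_*\}|$, up to an error that is negligible uniformly in $\alpha$. We integrate against $d(\alpha^{1/2})$, and use $w_*'/w_*\to1$ and the room in \eqref{eq:mass}. This gives item 4.
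\end{proof}

To prove the theorem we nest the cycles in space and time, glue them together, and put all errors into the force.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Parameters.} We index the cycles by $i$, and exchange the roles of $x$ and $y$ in every second one. We start with $K=K_0$, a large $P_1$, $\Lambda_1=A^{K_0}$ and $h_1=\pi(1-\eta)$. The ratio $\xi=\log\Lambda_1/\log P$ evolves by
\[
\xi\mapsto\frac{\xi+16250K}{1+K^{-1}+o(1)} .
\]
While $K$ is fixed, $\xi$ stays in $[K^2,10^5K^2]$ and tends to $16250K^2$. We raise $K$ by one when it has been fixed for at least $2K+1$ cycles and the next cycle has $P\ge P_0(K+1)$ and $\xi\ge(K+1)^2$. Then \eqref{eq:range} always holds, $K_i\to\infty$ and $K_i^2\le K_0^2+i$.

Consequently $\log\log P_i\ge\log\log P_1+c\sqrt{i-1}$ for some $c>0$. So $\sum_i(\eps_i^{1/4}+P_i^{-1})\to0$ as $P_1\to\infty$, and we may assume that $h_i\ge\pi(1-2\eta)\ge1$, decreasing $\eta$ if necessary. Let $t_i$ be the length of cycle $i$, and let $\Gamma_i$ be its tilt for ordinary viscosities. We set $\sigma_i=-\sum_{l\ge i}\Gamma_l(1)$. These slopes are admissible, and $\sigma_{i+1}=\sigma_i+\Gamma_i(1)$.

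\emph{The first datum.} Let $\Theta$ be the Fourier truncation at degree $P_1$ of
\[
\frac2\pi\arctan\frac{\cos s_1}{\eta^4w_*} .
\]
It is an $(\eps,1/Q,C\eta^3w_*)$-square wave with $|\Theta|\le1$. With $v_0=0$, $\omega_1=0$ and $\varphi_1=\Lambda_1y$, it is a layered datum of mass at least $1-C\eta$.

Let $\nu_j$ be the terminal viscosity of cycle $j$. Then $\nu_j\to0$, and $\nu_j$ is ordinary for all earlier cycles. Proposition~\ref{prop:cycle} gives approximate solutions $u^1,\dots,u^j$, and all the data have mass at least $1-C\eta$. We use the global frame
\[
\gamma=\sigma_1z\,\zeta^0(z)+\sum_{i\le j}\Gamma_i(t)\,\zeta^i(z)\,z ,
\]
with the terminal tilt for $i=j$. Here $\zeta^i$ is the cutoff of cycle $i$, and $\zeta^0\in C_c^\infty(-\pi,\pi)$ equals $1$ on the first slab.

Let $u^0=\alpha(t)(0,0,\Theta^j(t,y))$, where $\alpha$ is a cutoff that vanishes near $0$ and equals $1$ for $t\ge1/2$. The trigonometric polynomial $\Theta^j$ solves $\partial_t\Theta^j=\nu_j(1+(\sigma_1^y)^2)\partial_y^2\Theta^j$ and equals $\Theta(\Lambda_1y)$ at $t=1-t_1$. For large $j$, this field and its residual in the frame $\sigma_1z\zeta^0$ are bounded in $C^\infty$ uniformly in $j$. For $t\ge1/2$ the residual is bounded by $1$, and it vanishes on the first slab.

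\emph{Matching.} We claim that $u^{i+1}-u^i$ is negligible on
\[
\{t\ge1-t_{i+1},\ \ h_{i+1}-\eps_{i+1}\le|z|\le h_{i+1}\}.
\]
There $\gamma=\sigma_{i+1}z$. Both physical velocities are invariant in the direction $(\sigma_{i+1},1)$. Up to negligible errors, they solve the unforced equations and agree initially.

Their components orthogonal to this direction solve the two-dimensional Navier--Stokes equations. Since $t_{i+1}|\nabla v^i|\le1$, the energy estimate shows that the difference of these components is negligible in $L^2$. The parallel components are passive scalars with polynomially bounded gradients, so their difference is negligible in $L^2$ too. Interpolation with the polynomial bounds of item 2 proves the claim. By the equations, the pressures also differ negligibly.

We may therefore replace $(u^i,p^i,f^i)$ by $(u^{i+1},p^{i+1},f^{i+1})$ on slab $i+1$ for $t\ge1-t_{i+1}$, interpolating with a cutoff in $z$ on the matching region. We do this for $i=0,\dots,j-1$.

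\emph{Corrections.} We subtract from $\theta$ its horizontal mean, and then subtract $\nabla\Delta_h^{-1}\dv_3u$ from $v$. The result is exactly divergence-free. These operations are local in $(t,z)$. So at each point they are negligible with respect to the last cycle present there.

Next we remove each jump belonging to cycle $i$, including the one at its start. To do so we add the jump multiplied by a linear ramp over the preceding time interval of length $\Lambda_1^{-1}$, where $\Lambda_1$ is that of cycle $i$. No later cycle has begun at these times.

After increasing $P_0(K)$, the residual created by all the errors and corrections of cycle $i$ has $C^{K_i}$ norm at most $1$. For the seeds this follows from item 1. For each fixed $i$, all derivatives of the residual are also bounded uniformly in $j$ on its intervals of smoothness, and these intervals do not depend on $j>i$. Returning to physical variables, we obtain an exact solution $U_j$ of \eqref{eq:NS}. It is continuous and piecewise smooth in time, with a piecewise smooth force $F_j$.

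\emph{Convergence of the forces.} Fix $k$. We may assume that $C_{k,K}\le P$ whenever $k\le K$. Since $K_i\ge k$ for all but finitely many $i$, item 2 gives
\[
\|F_j(t)\|_{C^k}\le M_k\Big(1+\sum_iA_i^{C(L+k)}\,\mathbf 1_{t\ge1-2t_i}\Big),
\]
with $M_k$ independent of $j$. Now $t_i\le A_i^{-K_i/3}$ and $K_i\to\infty$. So the right side belongs to $L^p(0,1)$ for every $p<\infty$.

On any interval $[0,t]$ with $t<1$, only finitely many cycles occur. By the Arzel\`a--Ascoli theorem, a subsequence of $F_j(t)$ converges in every $C^k$ for almost every $t$. Dominated convergence gives \eqref{eq:force}.

\emph{Energy.} By item 6, $|U_j|\le1+\eta$ if $P_1$ and $j$ are large. By item 5 for cycle $j$,
\[
2\nu_j\int_{1-t_1}^1\|\nabla_3U_j\|_{L^2}^2\,dt\ge1-C\eta .
\]
Moreover $\int_{1-t_1}^1\|F_j\|_{L^\infty}\,dt\le C\sum_it_iA_i^{CL}\le\eta$ for large $P_1$. The energy identity \eqref{eq:energy} on $[1-t_1,1]$ then gives $\|U_j(1)\|_{L^2}^2\le C\eta$.

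Finally, we extend $U_j$ and its pressure smoothly beyond $t=1$ and mollify them in time. For a sufficiently small mollification scale, the force becomes smooth and changes by at most $1/j$ in $L^j_tC^j_x$. The quantities in \eqref{eq:main} change by as little as we wish. Renaming $\eta$ completes the proof.
\end{proof}

\appendix

\section{Estimates for profiles}\label{app:lin}

\begin{proof}[Proof of Lemma~\ref{lem:fixed}]
Consider the profiles that are $\lesssim P^\alpha$ for some $\alpha$, modulo negligible ones. On this space $\|H\|=\inf\{e^\alpha:H\lesssim P^\alpha\}$ defines a submultiplicative ultrametric. The space is complete by Borel summation. Indeed, if $H_l\lesssim P^{-\alpha_l}$ with $\alpha_l\to\infty$, then $\sum_l\mathbf 1_{P\ge P_l}H_l$ represents the sum of the series, provided $P_l\to\infty$ fast enough. This summation preserves supports and independence of $z$. It also justifies the Neumann series used above.

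Let $P^C$ dominate the constants in the hypotheses, and give $V$ the norm $\max_i\|P^{-2Ci}V_i\|$. By \eqref{eq:hier}, $\mathcal N$ contracts by the factor $\|P^{-C}\|<1$. It maps the ball of radius $\|P^CA^{-1}\|$, which lies in its domain, into itself. The contraction principle concludes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mult}]
Decompose the symbol dyadically. Since $\nabla^0$ costs $O(\Lambda_0)$, the frequencies above $\Lambda_1$ contribute a negligible term. There remain at most $C\log\Lambda_1=P^{o(1)}$ pieces. After lifting to $\R^2$, each has the form
\[
\int_{\R^2}k\big(X(a)-X(a+b)\big)\,H(a+b)\det\nabla_aX(a+b)\,db,
\]
where $\int|\xi|^l|\nabla^lk(\xi)|\,d\xi\le C_lM$. A derivative $\partial$ in $(t,a,z)$ that falls on $k$ produces a factor $\partial X(a)-\partial X(a+b)$. This factor, and each of its derivatives, is bounded by $|b|$ times the corresponding weights. Also $|b|\le2|X(a)-X(a+b)|$. So each piece costs $M$. The same computation applies to the derivative along a segment joining two maps $X$, which gives the Lipschitz bound.
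\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
We first fix $(b,z)$ and prove Sobolev estimates in $(r,s)$ with constants $P^{o(1)}$. For (i) these are the usual transport estimates.

For (ii), let $\Pi_2$ be the projection onto the modes $e^{ils}$ with $|l|\ge2$. Put $Z=H_{ss}+H$, so that $Z=\Pi_2Z$. Then
\[
\mathcal MZ_t+\Pi_2\{\Psi^0,Z\}=\Pi_2R,
\]
where $\mathcal M$ is the multiplier $(1-l^{-2})^{-1}\in[1,4/3]$. The operator $\Pi_2\{\Psi^0,\cdot\}$ is skew-symmetric on the range of $\Pi_2$, and $\mathcal M$ and $\Pi_2$ commute with derivatives. Galerkin approximation and energy estimates give a solution, with $H^k$ bounds that lose no derivative and have constants $\exp(C_k\eps^{-C_k})$. The modes $l=\pm1$ of $H$ do not enter this equation. They are recovered by a time integration, at the cost of one derivative. Off $\supp\chi$, problems (i) and (ii) reduce to time integration, which gives the statement about supports.

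For (iii) we use elliptic regularization, as in \cite{KN}. Subtracting $(t-1)H_t(0)$, we may assume that $H_t(0)=0$. Write $\|\cdot\|$ for the norm of $L^2_{t,r}$. We apply $\partial_r^k$, multiply by $-\partial_r^kH$, and integrate by parts until only squares remain. This gives
\[
\|\partial_r^kH_t\|^2+\tfrac12\|\chi\partial_r^{k+1}H\|^2\le C_k\iint|(\chi^2)''|\,|\partial_r^kH|^2+P^{o(1)}\sum_{l<k}\|\partial_r^lH\|^2+\|\partial_r^kR\|\,\|\partial_r^kH\|,
\]
where the first two terms on the right are absent for $k=0$.

Since $\chi\ge0$, Glaeser's inequality $\chi'^2\le2\|\chi''\|_\infty\chi$ gives $|(\chi^2)''|\le P^{o(1)}\chi$. The first term on the right is therefore at most
\[
\tfrac14\|\partial_r^kH\|^2+P^{o(1)}\|\chi\partial_r^kH\|^2 .
\]
We have $\|\partial_r^kH\|\le\|\partial_r^kH_t\|$ because $H(1)=0$, and $\|\chi\partial_r^kH\|$ is controlled by the estimate of order $k-1$. By induction, $\|H_t\|_{L^2H^k}\le P^{o(1)}\|R\|_{L^2H^k}$. The estimate is uniform when a positive constant is added to $\chi^2$, and that problem is solvable by the Lax--Milgram theorem. Passing to the limit gives a solution, which is unique by the case $k=0$.

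Now we differentiate in $(b,z)$. A derivative that falls on $\chi$ costs only its weight in step $n-1$. It produces a source with at most two further derivatives of the solution in $(r,s)$, and these cost $P^2$. The weights of $(b,z)$ in step $n$ are larger by exactly this factor, so induction on the number of derivatives closes. Time derivatives are read from the equations. Finally, Sobolev embedding loses a fixed number of derivatives, that is, a factor $P^C$.
\end{proof}

\section{Construction of the rolls}\label{app:rolls}

\begin{proof}[Proof of Lemma~\ref{lem:rolls}]
\emph{The shape.} Let $\varrho(y)=\sqrt{1-y^2}$. For $\alpha\in[\pi/6,\pi/2-\eps]$ put $y_1=\sin\alpha-\eps^2$ and $y_0=y_1-\eps^{10}$, so that $\varrho(y_1)\ge\eps$. Let $\tilde H$ be even and equal to $\varrho$ on $[0,y_0]$. On $[y_0,y_1]$ let $\tilde H''$ be $\varrho''$ times a cutoff that decreases from $1$ to $0$, and let $\tilde H$ be affine beyond $y_1$. Define $H$ by composing $\tilde H$ with a convex smoothing of $x\mapsto x_+$ that changes it only for $|x|\le\eps/2$.

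Then $H\ge0$ is nonincreasing in $|y|$, satisfies $H\ge\varrho$ for $|y|\le y_1$, and is convex for $y\ge y_1$. It is supported in $[-y_2,y_2]$, where $\tilde H(y_2)=-\eps/2$. We have $y_2\le3$, and $|y_2-1|\le C\eps^2$ when $\alpha=\pi/2-\eps$.

Put $V=HH'$. Then $V'=-1$ on $[0,y_0]$ and $V'\ge0$ beyond $y_1$. On $[y_0,y_1]$ we have $|H'-\varrho'|\le\eps^7$, so $V'\ge-1-C\eps^6$ there. Hence
\[
V'\ge-\varpi^2,\qquad\varpi:=\sqrt{1+\eps^3}.
\]

Let $t=\kappa(\pi/2-\eps)$. Choose $\alpha$ smoothly in $t$, with $\alpha=t$ for $t\ge\pi/5$ and $\alpha\in[\pi/6,\pi/5]$ otherwise. We set
\[
\chi_\kappa(r)=t\,\ell\,H(r/\ell),\qquad\ell=(\pi/2-2\eps^{1/4})/y_2 .
\]
The two rolls in $\chi$ are supported in $I_+$ and $I_-$. We consider one of them and drop the sign.

In the variable $y=(r-\tilde c)/\ell$, the backward characteristics solve $y'=-H\cos s$ and $s'=H'\sin s$ for a time $t$. Along them $H\sin s$ is conserved and $y''=V(y)$. Let $R(y,s)$ be the final value of $y$. Let $Z$ be the derivative of the current $y$ with respect to its starting value. Then
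\begin{equation}\label{eq:mprime}
\tilde\Theta=\Theta(\tilde c+\ell R),\qquad\partial_r\langle\tilde\Theta\rangle=\big\langle\Theta'(\tilde c+\ell R)\,Z(t)\big\rangle,
\end{equation}
and $Z''=V'Z$, $Z(0)=1$, $Z'(0)=-H'(y)\cos s$. By Sturm comparison, a solution that starts positive stays above the solution of $Z''=-\varpi^2Z$ with the same data, as long as the latter is positive. Note that $\cos\varpi t\ge\eps/3$. By symmetry we assume $y\ge0$ and $\sin s\ge0$.

\emph{Proof of (a) for $y\ge y_1$.} Let $\Sigma$ be the corresponding variation of $s$. Then
\[
Z'=-H'\cos s\;Z+H\sin s\;\Sigma,\qquad\Sigma'=H''\sin s\;Z+H'\cos s\;\Sigma .
\]
While the characteristic stays in $\{y\ge y_1\}$, the off-diagonal coefficients are nonnegative. So $\Sigma\ge0$ and $Z\ge e^{-C/\eps}$ there. If the characteristic leaves this region, then at that moment $\cos s\ge0$, and hence $Z'\ge0$. Sturm comparison gives $Z(t)\ge(\eps/3)e^{-C/\eps}$ in either case, and (a) follows from \eqref{eq:mprime}.

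\emph{Proof of (a) for $y\le y_1$ and $t\le\pi/5$.} Here $|Z'(0)|\le\tan(\pi/5)$. Sturm comparison gives $Z(t)\ge1/3$.

\emph{Proof of (a) for $y\le y_1$ and $t\ge\pi/5$.} Now $Z(t)$ can be negative, but only where $\Theta'$ is small. If $\cos s\ge0$ or $y\le\eps/10$, then $Z'(0)\ge-\eps/9$, so $Z(t)\ge\eps/5$. Otherwise $y'(0)\ge0$, and comparison applied to $y''\ge-\varpi^2y$ gives $R\ge\eps^2/30$. Thus
\begin{equation}\label{eq:pos}
Z(t)\ge\eps/5\quad\text{whenever }R<\eps^2/30 .
\end{equation}

We next show that $|\partial_yR|+|\partial_sR|\le\eps^{-C}$. Orbits with $H\sin s\ge0.99$ are harmonic, so we consider the others. Glaeser's inequality gives $|(H^{-1/2})'|\le\eps^{-C}$ along the orbit, so $H\ge\eps^C$ on it. For $|y|\ge0.1$ we have $|H'|\ge\min(0.1,H/3)$, using convexity beyond $y_1$. For $|y|\le0.1$ we have $y'^2=H^2-(H\sin s)^2\ge0.009$. Hence $y'^2+V^2\ge\eps^C$ along the orbit. Write any solution of the variational equation as
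\[
(Z,Z')=\alpha_1\,(y',V)+\alpha_2\,\frac{(-V,y')}{y'^2+V^2}.
\]
The pair $(y',V)$ is itself a solution. Therefore $\alpha_2$ is a constant Wronskian and $|\alpha_1'|\le\eps^{-C}|\alpha_2|$. This gives the bound.

For $s=0$ we have $y'=-H\le-\varrho$ while $|y|\le y_1$. Since $\arcsin y\le t-\eps^2$, this gives $R\le-\eps^2/2$. For $s=\pi$ we have $R\ge1/3$. So, as $s$ varies, $\tilde c+\ell R$ crosses $[c-w,c+w]$, over which $\Theta$ changes by at least $1$. By \eqref{eq:pos} and the bound on $\partial_sR$, these values of $s$ contribute at least $\eps^C$ to $\langle|\Theta'|Z(t)\rangle$.

Where $Z(t)<0$, Definition~\ref{def:square} and \eqref{eq:pos} give $|\Theta'|\le Cw\eps^{-4}$. The negative contribution is thus at most $w\eps^{-C}$. The exponents do not depend on $C_*$, and $\Theta'$ has a constant sign on the roll. Taking $C_*$ large proves (a).

\emph{Proof of (b).} Now $t=\pi/2-\eps$ and $\ell=\pi/2+O(\eps^{1/4})$, where in this appendix $O$ has its usual meaning. Let $B$ consist of the points of the two rolls with $\varrho(y)\ge\eps^{1/4}$. Then $|B|\ge1-C\eps^{1/4}$.

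Take such a $y$, and take $s$ in one of the intervals $I_\pm$ for the parameter $\eps/2$. Then $|H\sin s|\ge\eps^{1/2}/2>H(y_0)$. So the orbit stays in the harmonic region, and
\[
R=y\cos t-\varrho(y)\sin t\cos s .
\]
In particular $|\partial_s\tilde\Theta|\ge\eps q$. The equation $\tilde c+\ell R=c$ has a solution $s=c'$ within $C\eps^{3/4}$ of $\pm\pi/2$, and
\[
(s-c')^2|\partial_s\tilde\Theta|\le\frac{w}{\ell\varrho\sin t}\cdot\frac{(s-c')^2|\sin s|}{(\cos s-\cos c')^2}.
\]
For $c'=\pm\pi/2$, the last factor equals $x^2\cos x/\sin^2x\le1$, where $x=s-c'$. By uniform continuity it is at most $1+o(1)$ in general.

Put $\beta=(1+o(1))\,2/(\pi\varrho)$. The formula for $R$ also shows that $|s-c'|\ge\beta w$ implies $|\tilde c+\ell R-c|\ge w$. So $\tilde\Theta(r,\cdot)$ is an $(\eps/2,\eps q,\beta w)$-square wave. Finally, as $\eps\to0$,
\[
\int_B\beta^{1/2}\longrightarrow\sqrt{\frac2\pi}\cdot\frac12\int_{-1}^1(1-y^2)^{-1/4}\,dy=\frac{\Gamma(3/4)}{\sqrt2\,\Gamma(5/4)}<0.96,
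\]
where $\Gamma$ is Euler's function.
\end{proof}

\end{document}
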